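\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{numbered}[lemma]{\unskip}
\newenvironment{para}[1]{\begin{numbered}\textbf{#1}}{\end{numbered}}

\newcommand{\Str}{\mathbf{Str}}
\newcommand{\Col}{\mathbf{Col}}
\newcommand{\Idem}{\mathbf{Idem}}
\newcommand{\Semi}{\mathbf{Semi}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\id}{id}

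\begin{document}

\begin{center}
{\Large Saavedra units and strict models\\[4pt] for weak higher categories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Saavedra unit is a cancellable idempotent. We show that all the weakness of a higher category can be produced by making one strict idempotent at each object cancellable. Take a strict $n$-category without identity $1$-arrows, with an arrow $I_x=I_xI_x$ at each object, and force these arrows to be units in the universal way. For every $1\le n\le\omega$, this construction is an equivalence of homotopy theories onto the $(\infty,n)$-categories. In particular, every monoidal $(\infty,m)$-category is presented by a strict semi-monoidal $m$-category with a single idempotent object. On the way we prove that strict $n$-categories with a subcategory of marked $1$-arrows form a model category, Quillen equivalent to Rezk's $\Theta_n$-spaces. This extends the theorem of Barwick and Kan on relative categories to all dimensions.
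\end{abstract}

\section*{Introduction}

\paragraph{Higher categories.}
Strict $n$-categories are easy to define, but when they are read directly as weak $n$-categories they give only a small part of the theory. Simpson~\cite{Simpson} showed that no strict $3$-groupoid realises the $3$-type of $S^2$. He conjectured that identities alone are to blame: composition and interchange can stay strict if the units are weakened, and the resulting objects should have the homotopy theory of all weak $n$-categories.

\paragraph{Units.}
With this conjecture in view, Kock~\cite{Kock-units} developed Saavedra's description of a unit in a monoidal category. It has two ingredients. The object $I$ is \emph{idempotent}, $II\simeq I$, and it is \emph{cancellable}, which for an idempotent amounts to multiplication by $I$ being an equivalence on each side. Joyal and Kock~\cite{JK} used such units in strict monoidal $2$-categories to model the simply connected $3$-types. In higher dimensions, Henry~\cite{Henry} proved a form of the conjecture for $\infty$-groupoids, in which only the so-called regular composites are strict; horizontal composition is not among them. Chanavat and Hadzihasanovic~\cite{CH} obtained a semi-strictification theorem within their diagrammatic model of $(\infty,n)$-categories.

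Here we treat the two ingredients differently. The idempotent is given, and is strict. Cancellability is \emph{imposed}, by a universal construction. Thus we start from a semi-category $C$ enriched in strict $(n-1)$-categories, with an arrow $I_x=I_xI_x$ at each object. We let $L(C,I)$ be the $(\infty,n)$-category obtained by adjoining identities and inverting the $I_x$. The main theorem (\ref{main}) is:
\begin{quote}\em
For every $1\le n\le\omega$, localising the category of pairs $(C,I)$ at the maps inverted by $L$ gives the $\infty$-category of all $(\infty,n)$-categories.
\end{quote}
In $C$ every associativity law and every interchange law is an equation, and so are the unit laws for identity $k$-arrows with $k\ge2$. There are no coherence cells.

\paragraph{Strict presentations.}
The closest earlier results come from homotopy theory. Homotopy types are modelled by categories (Quillen; Thomason~\cite{Thomason-model} supplied a model structure), and connected ones by monoids (McDuff~\cite{McDuff}; Chuang, Holstein and Lazarev~\cite{CHL}). They are also modelled by strict $n$-categories (Gagna~\cite{Gagna}), and the corresponding model structure, conjectured by Ara and Maltsiniotis~\cite{AM}, was recently obtained in~\cite{OpenAI}. In these theorems all cells are inverted.

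Non-invertible $1$-arrows survive in the theorem of Barwick and Kan~\cite{BK}, that relative categories model $(\infty,1)$-categories, and in its monoidal version by Arakawa~\cite{Arakawa}. The higher model of Barwick and Kan~\cite{BK-n} uses ordinary categories with $n+1$ subcategories. In our models, the $k$-arrows of the weak $n$-category and their composites come from $k$-arrows and composites in a strict globular one.

\paragraph{Overview of results.}
Section~\ref{Sec:prelim} fixes conventions and proves two lemmas on localisation. In Section~\ref{Sec:coloured} we allow any subcategory of $1$-arrows to be inverted, and obtain a model category Quillen equivalent to $\Theta_n$-spaces (\ref{model}).

The main theorem is stated in Section~\ref{Sec:Saavedra} and proved in the two sections after it. Section~\ref{Sec:free} reduces it to a question about simplicial objects. Section~\ref{Sec:monoid} contains the decisive step (\ref{h}). A simplicial $n$-category is replaced by a semi-direct product with one fixed countable monoid, and this monoid is killed by inverting a single idempotent.

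Section~\ref{Sec:monoidal} treats monoidal categories (\ref{monoidal}). It also shows that the strict model can be chosen so that the localisation is explicit: the weak hom objects are homotopy quotients of the strict ones by a contractible monoid of weak units (\ref{homs}).

\paragraph{Scope.}
Our theorem is a variant of Simpson's conjecture, and does not decide its literal form. In that form, as in Kock's fair $n$-categories~\cite{Kock-fair}, the units are cancellable from the outset, so that the strict hom objects are already the correct ones. Here localisation changes the hom objects. In return, the result holds in all dimensions, with non-invertible cells, with all globular composites strict, and for the whole homotopy theory.

\section{Strict and weak $n$-categories}\label{Sec:prelim}

Fix $1\le n\le\omega$, with the convention $\omega-1=\omega$. The word \emph{arrow} means $1$-arrow. Colimits of spaces and of weak $n$-categories are homotopy colimits.

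\begin{para}{Strict $n$-categories.}
Let $\Str$ be the category of small categories enriched in strict $(n-1)$-categories. It is locally presentable and cartesian closed. A \emph{natural transformation} is a strict functor $C\times[1]\to D$.

Put $\Theta_0=\{*\}$. For finite $n$, let $\Theta_n\subset\Str$ be the full subcategory of the objects $[m](\theta_1,\dots,\theta_m)$ with $\theta_i\in\Theta_{n-1}$. Such an object is freely generated by objects $0,\dots,m$ and hom objects $\theta_i$ from $i-1$ to $i$. Let $\Theta_\omega$ be the union of the $\Theta_n$, and write $\Sigma\theta=[1](\theta)$. We identify $C\in\Str$ with its nerve, the presheaf $\theta\mapsto C_\theta=\Str(\theta,C)$. Thus
\begin{equation}\label{nerve}
C_{[m](\theta_1,\dots,\theta_m)}=\coprod_{x_0,\dots,x_m}\ \prod_{i=1}^m C(x_{i-1},x_i)_{\theta_i}.
\end{equation}
The nerve is fully faithful~\cite{Berger}, and preserves limits, sums and filtered colimits. A functor from $[m](\theta_1,\dots,\theta_m)$ to an ordinary category factors uniquely through $[m]$.
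\end{para}

\begin{para}{Weak $n$-categories.}\label{weak}
Let $\Cat_n$ be the $\infty$-category of $(\infty,n)$-categories. It is the reflective localisation of presheaves of spaces on $\Theta_n$ at Rezk's Segal and completeness maps~\cite{Rezk}. For $n=\omega$ we use these maps in all finite dimensions, and no others. Write $\lambda$ for the reflection, so that a strict $n$-category $C$ gives $\lambda C\in\Cat_n$. We use two known results, both for finite $n$.
\begin{itemize}
\item[(a)] (Rezk~\cite{Rezk}.) The functor $\lambda$ preserves finite products, and $\Cat_n$ is cartesian closed.
\item[(b)] (Bergner--Rezk~\cite{BR}; see also \cite[A.3.2.4]{HTT}.) Let $\V$ be Rezk's cartesian model category of simplicial presheaves on $\Theta_{n-1}$. The $\V$-enriched categories form a left proper model category, in which the maps $\{0,1\}\to\Sigma\theta$ are cofibrations. Formula~\eqref{nerve} followed by $\lambda$ identifies its homotopy theory with $\Cat_n$. The hom objects of $\lambda\CC$ are the $\lambda(\CC(x,y))$, and each of its objects is equivalent to an object of $\CC$.
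\end{itemize}
For $m<n$ the inclusion $\Theta_m\to\Theta_n$ has a left adjoint $\tau$, which collapses the cells above dimension $m$. The functor $\tau^*$ on presheaves preserves limits, colimits, nerves, and the Segal and completeness maps. It therefore induces a colimit-preserving functor $\Cat_m\to\Cat_n$, compatible with nerves.

This also gives (a) for $n=\omega$. One has to see that $\lambda$ inverts $f\times\theta$ for each Segal or completeness map $f$, and both factors come from some finite~$m$.
\end{para}

\begin{para}{Coloured $n$-categories.}\label{colimits}
Extending the terminology of~\cite{Kock-fair}, a \emph{coloured $n$-category} $X=(C,W)$ is a strict $n$-category with a set $W$ of arrows that contains the identities and is closed under composition. With colour-preserving strict functors, these form a locally presentable category $\Col$. Let
\[
LX=(\lambda C)[W^{-1}]\in\Cat_n
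\]
be the pushout of $\lambda C\leftarrow W\times[1]\to W$. By completeness, $\Map(LX,\DD)$ is the union of those components of $\Map(\lambda C,\DD)$ that invert $W$.

The universal property has the following consequence. Suppose that a cocone $X_j\to X$ in $\Col$ is a homotopy colimit on nerves, and that each coloured arrow of $X$ comes from a coloured arrow of some $X_j$. Then $LX\simeq\colim LX_j$. In particular, $L$ preserves filtered colimits.
\end{para}

\begin{para}{Homotopy theories.}
Each category $\A$ considered below comes with a functor $L:\A\to\Cat_n$. Its \emph{weak equivalences} are the maps inverted by $L$. Its \emph{homotopy theory} is the $\infty$-category $\A[w^{-1}]$ obtained by inverting them. Suppose that two functors in opposite directions preserve weak equivalences, and that both composites are joined to the identity by zigzags of natural weak equivalences. Then they induce inverse equivalences of homotopy theories.
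\end{para}

\begin{lemma}\label{homotopy}
Let $F,G:X\to Y$ be maps in $\Col$, related by a natural transformation whose components become invertible in $LY$. Then $LF\simeq LG$.
\end{lemma}

\begin{proof}
By \ref{weak}(a) and the universal property of $LX$, it suffices to prove the following for $\CC,\DD\in\Cat_n$: an arrow of $\Fun(\CC,\DD)$ with invertible components is invertible. The $\CC$ for which this holds are closed under colimits and include the point. By the Segal condition it remains to treat $\CC=\Sigma\theta$.

The objects of a cell of $\Sigma\theta\times[1]$ form a chain in $[1]\times[1]$. So its nerve is the union of $[2](\theta,*)$ and $[2](*,\theta)$ along the diagonal copy of $\Sigma\theta$. Collapse the edges $\{0\}\times[1]$ and $\{1\}\times[1]$ in $\Cat_n$. By the Segal condition each of the three pieces then projects by an equivalence to $\Sigma\theta$, and hence so does their pushout. A transformation with invertible components therefore factors through the projection $\Sigma\theta\times[1]\to\Sigma\theta$, and is invertible.
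\end{proof}

\begin{para}{The Grothendieck construction.}
Let $J$ be a small category and $F:J\to\Col$ a functor. We write $ux$ for $F(u)(x)$. The strict $n$-category $\int F$ has as objects the pairs $(j,x)$ with $x\in F(j)$. Its hom objects and composition are
\[
\textstyle(\int F)((i,x),(j,y))=\coprod_{u:i\to j}F(j)(ux,y),
\qquad (v,g)\circ(u,f)=(vu,\,g\circ vf).
\]
We colour the arrow $(u,f)$ when $f$ is coloured.
\end{para}

The next lemma and its proof adapt Thomason's homotopy colimit theorem~\cite{Thomason-hocolim}.

\begin{lemma}\label{Groth}
There is an equivalence $L\int F\simeq\colim_J LF$, natural in $F$. If $F$ is constant at $X$, it identifies the projection $J\times X\to X$ with the canonical map $\colim_J LX\to LX$.
\end{lemma}

\begin{proof}
Put $Y=\int F$ and $Y_j=Y\times_J(J/j)$, with the colours inherited from $Y$. We have maps $Y\leftarrow Y_j\to F(j)$, natural in $j$. The second, $\rho$, sends $(i,x,a:i\to j)$ to $ax$. It has the section $\sigma(x)=(j,x,\id)$, and the coloured arrows $(a,1_{ax})$ form a natural transformation $\id\Rightarrow\sigma\rho$. So $\rho$ is a weak equivalence by~\ref{homotopy}.

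For a cell $c\in Y_\theta$, let $i(c)\in J$ be the image of its last object. Then
\[
(Y_j)_\theta=\coprod_{c\in Y_\theta}J(i(c),j).
\]
The homotopy colimit of a representable functor is a point. Hence \ref{colimits} applies, and $LY\simeq\colim LY_j\simeq\colim LF(j)$. For constant $F$, the map $\rho$ is the composite $Y_j\to Y\to X$, which gives the last assertion.
\end{proof}

\section{The model category of coloured $n$-categories}\label{Sec:coloured}

\begin{thm}\label{model}
The category $\Col$ has a left proper combinatorial model structure whose weak equivalences are the maps inverted by $L$. It is Quillen equivalent to $\Theta_n$-spaces, and $L$ induces an equivalence $\Col[w^{-1}]\simeq\Cat_n$.
\end{thm}

The proof needs two lemmas. In this section, the objects of $\Theta_n$ have only their identities coloured, while posets written as a second factor have all arrows coloured.

\begin{para}{The classification diagram.}
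For $X=(C,W)$ define a simplicial presheaf $\mathcal NX$ on $\Theta_n$ by
\[
\mathcal NX(\theta)_m=\Col(\theta\times[m],X).
\]
So $\mathcal NX(\theta)$ is the nerve of the category of strict functors $\theta\to C$ and natural transformations with coloured components.
\end{para}

\begin{lemma}\label{Rezk-nerve}
There is a natural equivalence $\lambda\mathcal NX\simeq LX$.
\end{lemma}

\begin{proof}
Let $C^{(m)}\subset C^{[m]}$ be the full sub-$n$-category on the chains of coloured arrows. Colouring componentwise gives a simplicial object $X^{(\bullet)}$ of $\Col$. As a presheaf of spaces, $\mathcal NX=\colim_m C^{(m)}$. Consider the natural maps
\[
\lambda\mathcal NX=\colim_m\lambda C^{(m)}\longrightarrow\colim_m LX^{(m)}\longleftarrow LX.
\]
The diagonal $X\to X^{(m)}$ has evaluation at $0$ as a retraction. The other composite maps to the identity by a transformation with coloured components. So the right-hand map is an equivalence, by~\ref{homotopy}.

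The left-hand map is the localisation at the coloured arrows of the $X^{(m)}$. We show that they are already invertible. Such an arrow is an $m$-simplex of $\mathcal NX(\Sigma *)$ whose vertices are coloured arrows of $X$, so we may take $m=0$. By naturality we may then take $X=[1]$, with its arrow coloured. In this case each $\mathcal NX(\theta)$ is the nerve of a poset with a greatest element. Hence $\lambda\mathcal NX$ is a point.
\end{proof}

\begin{para}{Cells.}
Let $P_m$ be the poset of nonempty chains of nonempty subsets of $[m]$, ordered by inclusion. Let $\partial P_m$ consist of the chains not containing the full subset $\top$. The nerves of these posets are $\Sd^2\Delta^m$ and $\Sd^2\partial\Delta^m$. Put
\[
\mathcal I=\{\,\theta\times\partial P_m\to\theta\times P_m\mid\theta\in\Theta_n,\ m\ge0\,\}.
\]
The functor $R=\Ex^2\mathcal N$ from $\Col$ to simplicial presheaves is corepresentable in each degree, so it has a left adjoint $K$. This left adjoint sends the generating projective cofibrations $\theta\times\partial\Delta^m\to\theta\times\Delta^m$ to the maps in $\mathcal I$. Since $\Ex$ preserves homotopy types, \ref{Rezk-nerve} gives $\lambda R\simeq L$.
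\end{para}

\begin{lemma}\label{pushout}
The functor $L$ preserves every pushout along a map in $\mathcal I$.
\end{lemma}

\begin{proof}
Drop the index $m$, and let $Y=X\sqcup_{\theta\times\partial P}(\theta\times P)$. Put
\[
P^0=P\setminus\{\{\top\}\},\qquad P^1=P\setminus\partial P,\qquad P^{01}=P^0\cap P^1.
\]
Let $\Pi$ be the poset $0<01>1$. Map $P$ to $\Pi$ by sending $\partial P$ to $0$, the chain $\{\top\}$ to $1$, and the rest to $01$. With $X$ placed over $0$, the pushout lies over $\Pi$.

Restriction of objects over $\Pi$ to an upward closed subset preserves colimits, because it has a right adjoint. This adjoint adds one object over each missing element $p$. The hom object from it to an object over $q$ is a single coloured arrow if $p\le q$, and is empty otherwise. Hence the restrictions of $Y$ to $\{0,01\}$, $\{1,01\}$ and $\{01\}$ are
\[
Y^0=X\sqcup_{\theta\times\partial P}(\theta\times P^0),\qquad\theta\times P^1,\qquad\theta\times P^{01}.
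\]
Each cell of $Y$ lies over a chain in $\Pi$. So the nerve of $Y$ is the union of the first two nerves along the third. The same holds for $\theta\times P$. By \ref{colimits}, $L$ takes the left-hand square and the outer rectangle of
\[
\begin{array}{ccccc}
\theta\times P^{01}&\longrightarrow&\theta\times P^0&\longrightarrow&Y^0\\
\downarrow&&\downarrow&&\downarrow\\
\theta\times P^1&\longrightarrow&\theta\times P&\longrightarrow&Y
\end{array}
\]
to pushouts. It therefore does the same for the right-hand square.

It remains to show that $X\to Y^0$ is a weak equivalence; this includes the case $\theta\times\partial P\to\theta\times P^0$. Deleting $\top$ defines a retraction $r:P^0\to\partial P$ with $r(p)\le p$. It induces a retraction $Y^0\to X$. The inequality is a natural transformation that is the identity on $\partial P$. Since $-\times[1]$ preserves pushouts in $\Str$, it extends to $Y^0$, with coloured components. Now apply~\ref{homotopy}.
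\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
We use Smith's theorem in the form \cite[A.2.6.13]{HTT}. A class $w$ and a set $\mathcal I$ of maps in a locally presentable category are the weak equivalences and generating cofibrations of a left proper combinatorial model structure, provided that:
\begin{itemize}
\item[(1)] $w$ contains the isomorphisms, has the two-out-of-three property, is closed under filtered colimits, and is generated under them by a set;
\item[(2)] $w$ is stable under pushout along pushouts of maps in $\mathcal I$;
\item[(3)] every map with the right lifting property for $\mathcal I$ is in $w$.
\end{itemize}
Condition (1) holds because $L$ is a functor between presentable $\infty$-categories that preserves filtered colimits, so that the preimage of the equivalences is accessible \cite[5.4.6.6]{HTT}. Condition (2) follows from~\ref{pushout}. If $f$ is as in (3), then $Rf$ is objectwise a trivial Kan fibration, so $Lf\simeq\lambda Rf$ is an equivalence. This gives the model structure.

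Give simplicial presheaves on $\Theta_n$ the left Bousfield localisation of the projective model structure whose weak equivalences are the maps inverted by $\lambda$. The identity functor is a Quillen equivalence from this to Rezk's injective version. Consider the transformation
\[
\eta_Z:\lambda Z\longrightarrow\lambda RKZ\simeq LKZ.
\]
It is an equivalence for $Z=\emptyset$ and for $Z=\theta$, since there the unit is an isomorphism. It is then an equivalence for $\theta\times\Delta^m$, since $\theta\times P_m\to\theta$ is a weak equivalence by~\ref{Groth}. Both $\lambda$ and $LK$ preserve filtered colimits and pushouts along generating cofibrations, the latter by~\ref{pushout}. Induction on $m$ shows that $\eta$ is an equivalence for $\theta\times\partial\Delta^m$, which is built from cells of lower dimension.

It follows that the naturality square of $\eta$ is a pushout for each cell attachment. By transfinite composition and retracts, it is a pushout for every cofibration. So $K$ preserves trivial cofibrations as well as cofibrations, and $\eta_Z$ is an equivalence for cofibrant $Z$. Since $R$ preserves and reflects all weak equivalences, $K\dashv R$ is a Quillen equivalence. The induced equivalence $\Col[w^{-1}]\to\Cat_n$ is $\lambda R\simeq L$.
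\end{proof}

\begin{para}{Historical remarks.}
For $n=1$, the equivalence of homotopy theories is due to Barwick and Kan~\cite{BK}, who use different cofibrations. Lemma~\ref{Rezk-nerve} for $n=1$ is a case of a theorem of Mazel-Gee~\cite{MG}, for which Arakawa and Cnossen~\cite{AC} gave a short proof in the same spirit as the one above. The argument of~\ref{pushout} is Thomason's argument for Dwyer maps~\cite{Thomason-model}. It works in every dimension because the factor $\theta$ is never subdivided.
\end{para}

\section{Saavedra units by localisation}\label{Sec:Saavedra}

\begin{para}{Idempotents.}
Let $\Semi$ be the category of pairs $(C,I)$, where $C$ is a small semi-category enriched in strict $(n-1)$-categories, and $I$ is a family of arrows $I_x:x\to x$ with $I_xI_x=I_x$. Morphisms preserve everything strictly. Let $\Idem$ be defined in the same way, but with $C$ a strict $n$-category.

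An object of $\Idem$ is coloured by the arrows $1_x$ and $I_x$, and this defines $L$ on $\Idem$. For $X\in\Semi$, let $X_+\in\Idem$ be the result of adjoining a new identity arrow at each object, and put $LX=L(X_+)$.

An arrow of an $(\infty,n)$-category is invertible exactly when composition with it is an equivalence on each side. Thus $L$ makes the idempotents cancellable, that is, Saavedra units, in the universal way.
\end{para}

\begin{thm}\label{main}
For every $1\le n\le\omega$, the functor $L$ induces equivalences
\[
\Semi[w^{-1}]\simeq\Idem[w^{-1}]\simeq\Cat_n.
\]
\end{thm}

The proof is completed at the end of Section~\ref{Sec:monoid}.

\begin{para}{Example.}
Let $C=\{1,2\}^2$ with the product $(i,j)(k,l)=(i,l)$, regarded as a semi-category with one object, and let $I=(1,1)$. Since $IaI=I$ for all $a$, inverting $I$ inverts everything. So $L(C,I)$ is the classifying space of the monoid $C_+$, which is $S^2$ by a computation of Fiedorowicz~\cite{Fiedorowicz}. The space in Simpson's counterexample is thus presented by a semigroup with four elements.
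\end{para}

\section{Free resolutions}\label{Sec:free}

In this section and the next, $\A$ denotes either $\Col$ or $\Idem$. The method of this section goes back to Dwyer and Kan~\cite{DK}.

\begin{para}{Free extensions.}
Let $B$ be an ordinary category with object set $O$. Let $G$ be a family of sets $G_\theta(x,y)$, indexed by $x,y\in O$ and $\theta\in\Theta_{n-1}$, and put $G(x,y)=\coprod_\theta G_\theta(x,y)\times\theta$. Define $B\langle G\rangle$ as the pushout in $\Str$ of
\begin{equation}\label{free}
\textstyle B\longleftarrow\coprod\{0,1\}\longrightarrow\coprod\Sigma\theta,
\end{equation}
with one summand for each element of $G$. Its hom object from $x$ to $y$ is the sum of all the products
\begin{equation}\label{words}
B(x,x_1)\times G(x_1,y_1)\times B(y_1,x_2)\times\dots\times G(x_r,y_r)\times B(y_r,y),
\end{equation}
where $r\ge0$, and the term for $r=0$ is $B(x,y)$.
\end{para}

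\begin{lemma}\label{free-pushout}
The functor $\lambda$ preserves the pushout~\eqref{free}.
\end{lemma}

\begin{proof}
Let $n$ be finite. Formula~\eqref{words} involves only sums and finite products, so it also computes the pushout of $\V$-categories. This is a pushout along a cofibration in a left proper model category, and \ref{weak}(b) gives the claim.

For $n=\omega$, write $G$ as the filtered union of its finite subfamilies. Each of these gives an $m$-category for some finite $m$. The claim follows because $\Cat_m\to\Cat_\omega$ preserves colimits.
\end{proof}

\begin{para}{The resolution.}
To $X\in\A$ with underlying $n$-category $C$, associate its object set $O$ and the family of sets $C(x,y)_\theta$. If $\A=\Col$, record also the graph of coloured arrows. This forgetful functor has a left adjoint, with values of the form $B\langle G\rangle$, in which the coloured arrows are those of $B$:
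\begin{itemize}
\item for $\Col$, $B$ is the free category on the given graph;
\item for $\Idem$, $B$ is the sum of $O$ copies of the monoid $\{1,I\}$ with $II=I$.
\end{itemize}
Let $T$ be the resulting comonad on $\A$. It does not change object sets.

Let $\iota:\Str\to\A$ be given by colouring the strictly invertible arrows, or by taking $I_x=1_x$, respectively. Then $L\iota\simeq\lambda$. The functor $\iota$ is fully faithful. Its left adjoint $Q$ inverts the coloured arrows strictly, and does not change object sets.
\end{para}

\begin{lemma}\label{resolution}
For $X\in\A$:
\begin{itemize}
\item[\rm(i)] the augmentation gives an equivalence $\colim_{[k]\in\Delta\op}LT^{k+1}X\simeq LX$;
\item[\rm(ii)] the unit $TX\to\iota QTX$ is a weak equivalence.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The comonad resolution becomes split after applying the forgetful functor. So each simplicial set $(T^{\bullet+1}X)(x,y)_\theta$ maps by a homotopy equivalence to the set $X(x,y)_\theta$. By~\eqref{nerve}, the augmentation is a homotopy colimit on nerves. Every coloured arrow of $X$ comes from one of $TX$, so \ref{colimits} applies.

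(ii) Write $TX=B\langle G\rangle$. Then $QTX=\overline B\langle G\rangle$, where $\overline B$ is the groupoid generated by $B$. By~\ref{free-pushout}, the map in question becomes a pushout of the map of classifying spaces $|B|\to|\overline B|$. The latter is the $1$-truncation of $|B|$. But $|B|$ is already a $1$-type: it is equivalent to a graph in the first case, and to the set $O$ in the second.
\end{proof}

\begin{para}{Simplicial objects.}
Let $s\A$ be the category of simplicial objects of $\A$ whose simplicial set of objects is constant. Define $s\Str$ likewise. On these categories put
\[
LX=\colim_{\Delta\op}LX_k\qquad\text{and}\qquad L\Lambda=\colim_{\Delta\op}\lambda\Lambda_k.
\]
\end{para}

\begin{prop}\label{simplicial}
The functor $\iota:s\Str\to s\A$ induces an equivalence of homotopy theories.
\end{prop}

\begin{proof}
For $X\in s\A$ put $\widetilde X_k=T^{k+1}X_k$. The colimit of a bisimplicial object is the colimit of its diagonal. So \ref{resolution} gives natural weak equivalences
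\[
X\longleftarrow\widetilde X\longrightarrow\iota Q\widetilde X.
\]
In particular, the functor $X\mapsto Q\widetilde X$ preserves weak equivalences. If $X=\iota\Lambda$, the left-hand map factors through the right-hand one by adjunction. This gives a natural weak equivalence $Q\widetilde{\iota\Lambda}\to\Lambda$.
\end{proof}

The same resolution shows that strict identity arrows make no difference.

\begin{prop}\label{semi}
The functor $X\mapsto X_+$ and the forgetful functor induce inverse equivalences between $\Semi[w^{-1}]$ and $\Idem[w^{-1}]$.
\end{prop}

\begin{proof}
The two functors are adjoint. By a triangle identity, it suffices to show that the counit $\varepsilon:X_+\to X$ is a weak equivalence for every $X\in\Idem$.

Suppose first that $X=Y_+$ with $Y\in\Semi$. Then $\varepsilon$ has a section $\sigma$, which fixes $Y$ and sends $1_x$ to the new identity of $X_+$. The old identities $1_x$ form a natural transformation $\id\Rightarrow\sigma\varepsilon$. They become invertible in $L(X_+)$, because $1_xI_x=I_x$. So \ref{homotopy} applies.

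For general $X$, each $T^{k+1}X$ has this special form, by~\eqref{words}. Adjoining identities adds a constant summand to the hom objects. Hence the proof of \ref{resolution}(i) also gives $\colim_k L((T^{k+1}X)_+)\simeq L(X_+)$. So $L\varepsilon$ is a colimit of equivalences.
\end{proof}

\section{A monoid of weak units}\label{Sec:monoid}

It remains to turn a simplicial object into a single object. The Grothendieck construction over $\Delta\op$ would create new objects, and arrows between them that have to be inverted. We avoid this by using a monoid in place of $\Delta\op$.

\begin{para}{The monoid $U$.}
Let $U$ consist of the identity of $\N$ and the bounded, weakly increasing maps $\N\to\N$. The product is $vu=u\circ v$. Let $e\in U$ be the constant map $0$. Then
\begin{equation}\label{absorb}
ue=e\qquad\text{for all }u\in U.
\end{equation}
Let $X$ be a simplicial object in a cocomplete category. Put
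\[
X_\infty=\colim_{f:\N\to[m]}X_m,
\]
the colimit over the opposite of the category of weakly increasing maps from $\N$ to objects of $\Delta$. The monoid $U$ acts on the left, by $f\mapsto f\circ u$.

The maps $p_k:\N\to[k]$ given by $i\mapsto\min(i,k)$ form a homotopy cofinal sequence. Indeed, $f$ factors through $p_k$ exactly when it is constant from $k$ onwards, and then it does so uniquely. Hence $X_\infty$ is the sequential colimit of $X_0\to X_1\to\cdots$ along the last degeneracies.

This colimit is of the kind used in Drinfeld's description of geometric realisation~\cite{Drinfeld}. Replacing $\Delta$ by a monoid is an idea familiar from the theory of test categories~\cite{Maltsiniotis}.
\end{para}

\begin{lemma}\label{U}
Let $\Phi$ be a functor to a cocomplete $\infty$-category that preserves sequential colimits. Then there is an equivalence
\[
\colim_U\Phi X_\infty\simeq\colim_{\Delta\op}\Phi X_k,
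\]
natural in $X$. In particular, the classifying space of $U$ is contractible.
\end{lemma}

\begin{proof}
Let $\mathbb D$ be the category with objects $\N$ and the $[k]$, whose morphisms are $\id_\N$ and the weakly increasing maps with finite image. It contains $\Delta$ and the monoid $U\op$ as full subcategories.

The left Kan extension of $X$ to $\mathbb D\op$ has value $X_\infty$ at $\N$. By the cofinality just noted, $\Phi$ preserves this Kan extension. So the colimit over $\mathbb D\op$ agrees with the colimit over $\Delta\op$.

Every object of $\mathbb D$ is a retract of $\N$. Hence restriction from $\mathbb D\op$ to $U$ is an equivalence on diagrams in an idempotent complete $\infty$-category. It preserves constant diagrams, so the colimit over $\mathbb D\op$ also agrees with the colimit over $U$. For the last assertion, take $X$ to be a point.
\end{proof}

\begin{para}{The semi-direct product.}
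For $X\in s\A$, let $hX$ be the Grothendieck construction of the action of $U$ on $X_\infty$. This action fixes the objects, so $hX$ has the same objects as $X$. Explicitly,
\[
(hX)(x,y)=U\times X_\infty(x,y),\qquad(v,g)\circ(u,f)=(vu,\,g\circ vf).
\]
For $\A=\Col$ we colour it as in Section~\ref{Sec:prelim}. For $\A=\Idem$ the action also fixes the $I_x$, and we equip $hX$ with the idempotents $(e,I_x)$. In both cases we get a functor $h:s\A\to\A$.
\end{para}

\begin{lemma}\label{one}
There is a natural equivalence $LhX\simeq LX$. If $X$ is constant at $X_0$, the projection $hX=U\times X_0\to X_0$ is a weak equivalence.
\end{lemma}

\begin{proof}
For $\Col$, combine \ref{Groth} with \ref{U} for $\Phi=L$.

For $\Idem$ the same argument applies, once we know that inverting the $(e,I_x)$ inverts all the arrows $(u,1_x)$ and $(u,I_x)$. By~\eqref{absorb},
\[
(u,1_x)\circ(e,I_x)=(e,I_x)=(u,I_x)\circ(e,I_x).
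\]
After localisation we may cancel $(e,I_x)$, and the claim follows.
\end{proof}

\begin{prop}\label{h}
The constant-diagram functor $c:\A\to s\A$ and the functor $h$ induce inverse equivalences of homotopy theories.
\end{prop}

\begin{proof}
By~\ref{one}, both functors preserve weak equivalences, and there is a natural weak equivalence $hc\to\id$.

For the other composite, let $X\in s\A$ and put $Z_{k,m}=X_{[k]\star[m]}$, where $\star$ is the ordinal sum. The two inclusions into the sum give augmentations
\[
Z_{k,\bullet}\to X_k\qquad\text{and}\qquad Z_{\bullet,m}\to X_m.
\]
Both have extra degeneracies, so they become colimit diagrams under any functor. Define $Y\in s\A$ by $Y_k=h(Z_{k,\bullet})$.

The first augmentation gives maps $Y_k\to hcX_k\to X_k$, which are weak equivalences by~\ref{one}. The second gives a map $Y\to chX$. By~\ref{one}, $L$ sends it to the equivalence
\[
\colim_k\colim_m LZ_{k,m}\simeq\colim_m\colim_k LZ_{k,m}\simeq\colim_m LX_m.
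\]
So $X\leftarrow Y\to chX$ is a zigzag of natural weak equivalences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the functors
\[
\Semi\xrightarrow{\ +\ }\Idem\xrightarrow{\ c\ }s\Idem\xleftarrow{\ \iota\ }s\Str\xrightarrow{\ \iota\ }s\Col\xleftarrow{\ c\ }\Col.
\]
Each commutes with $L$ up to natural equivalence. Each induces an equivalence of homotopy theories, by \ref{semi}, \ref{h} and \ref{simplicial}. Finally, $L$ induces an equivalence on $\Col[w^{-1}]$ by~\ref{model}.
\end{proof}

\section{Monoidal categories and hom objects}\label{Sec:monoidal}

In this section $n$ is finite, and $\V$ is as in~\ref{weak}(b). Taking nerves of hom objects identifies $s\Str$ with a full subcategory of the $\V$-categories. On this subcategory $L$ agrees with $\lambda$.

\begin{lemma}\label{enriched}
For every $\V$-category $\CC$ there is a natural map $\Lambda\to\CC$ with $\Lambda\in s\Str$, which is the identity on objects and gives weak equivalences of simplicial sets $\Lambda(x,y)_\theta\to\CC(x,y)_\theta$.
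\end{lemma}

\begin{proof}
In each simplicial degree, $\CC_k$ is a category enriched in presheaves of sets on $\Theta_{n-1}$. The free such category on a family $G$ with object set $O$ is $O\langle G\rangle$, which is a strict $n$-category by~\eqref{words}. Let $T$ be the corresponding comonad, and put $\Lambda_k=T^{k+1}\CC_k$. For fixed $k$, the resolution $T^{\bullet+1}\CC_k\to\CC_k$ is split on each set of cells, as in~\ref{resolution}(i). Passing to the diagonal gives the claim.
\end{proof}

\begin{thm}\label{monoidal}
Let $0\le m<\omega$. Consider the pairs $(C,I)$ consisting of a strict $m$-category $C$ with a strictly associative strict functor $C\times C\to C$, and an object $I$ with $II=I$. Their homotopy theory is equivalent to the $\infty$-category of monoidal $(\infty,m)$-categories. The pair $(C,I)$ corresponds to the one with delooping $L(C,I)$.
\end{thm}

\begin{proof}
Take $n=m+1$, so that these pairs are the objects of $\Semi$ with one object. All the functors and zigzags in \ref{semi}, \ref{h}, \ref{simplicial} and \ref{enriched} preserve object sets. They therefore identify the homotopy theory of the pairs with that of monoids in $\V$, compatibly with $L$.

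By~\ref{weak}(b), a map of such monoids is a weak equivalence exactly when it is one in $\V$. Now $\V$ is a combinatorial monoidal model category in which every object is cofibrant. By \cite[4.1.8.4]{HA}, the homotopy theory of its monoids is the $\infty$-category of associative algebras in $\V[w^{-1}]$. These are the monoidal $(\infty,m)$-categories.
\end{proof}

\begin{para}{Braidings.}
An $E_k$-monoidal $(\infty,m)$-category can be recovered from its $(k-1)$-fold delooping by taking iterated endomorphisms of the unit~\cite[\S6.3]{GH}. So it is presented by a strict semi-monoidal $(m+k-1)$-category with an idempotent object. For $m=1$ and $k=2$ this parallels the theorem of Joyal and Kock~\cite{JK} on braided monoidal categories, except that here the endomorphisms of $I$ are taken after localisation.
\end{para}

In general, the hom objects of a localisation involve zigzags and a completion. For suitable models neither is needed. If a monoid $U$ acts on a set $S$, write $S\hq U$ for the homotopy quotient, which is the classifying space of the category of elements.

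\begin{thm}\label{homs}
Let $\CC$ be a $\V$-category, for instance one with fibrant hom objects presenting a given $(\infty,n)$-category. There is a pair $(C,I)$ with the same objects and with $L(C,I)\simeq\lambda\CC$, together with monoids $U_x$ of arrows $x\to x$ containing $I_x$, such that:
\begin{itemize}
\item[\rm(i)] each $U_x$ has contractible classifying space;
\item[\rm(ii)] $\CC(x,y)_\theta\simeq C(x,y)_\theta\hq U_y$, naturally in $\theta\in\Theta_{n-1}$;
\item[\rm(iii)] precomposition with any element of $U_x$ is a homotopy equivalence of $C(x,y)_\theta\hq U_y$.
\end{itemize}
\end{thm}

\begin{proof}
Take $\Lambda$ from~\ref{enriched}, and put $(C,I)=h\iota\Lambda\in\Idem$. Then $L(C,I)\simeq\lambda\CC$ by~\ref{one}. By~\ref{semi} this remains true if we forget the identities. Let $U_x=\{(u,1_x)\mid u\in U\}$. Assertion (i) is part of~\ref{U}.

Let $S$ be the simplicial set $\Lambda(x,y)_\theta$. Then $C(x,y)_\theta=U\times S_\infty$, with $U_y$ acting diagonally. Also $S_\infty\hq U\simeq|S|\simeq\CC(x,y)_\theta$, by \ref{U} and~\ref{enriched}. Precomposition with $U_x$ changes only the first coordinate. So (ii) and (iii) both follow if the projection
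\[
(U\times S_\infty)\hq U\longrightarrow S_\infty\hq U
\]
is a homotopy equivalence.

Let $E$ be the nerve of the ordered set $\N$, which is contractible. Then $E_\infty\subset U$ is the set of bounded maps. By~\ref{U}, the projection restricts to a homotopy equivalence on
\[
(E_\infty\times S_\infty)\hq U\simeq|E\times S|.
\]
It remains to compare the categories of elements of $E_\infty\times S_\infty$ and of $U\times S_\infty$. The first is a full subcategory of the second, and the missing objects are the pairs $(1,s)$. The comma category of the inclusion under $(1,s)$ is the category of elements of $E_\infty$, which is contractible by~\ref{U}. Quillen's Theorem~A now shows that the inclusion is a homotopy equivalence.
\end{proof}

\begin{para}{Remark.}
A fair monoidal category in the sense of~\cite{Kock-units} has a strictly multiplicative, contractible family of units, each of them cancellable. The models of~\ref{homs} have the same shape, with two changes. Contractibility refers to the classifying space of the monoid of units, and the units become cancellable on one side once they have been divided out on the other.
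\end{para}

\end{document}
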